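\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\f}{\mathsf{f}}
\DeclareMathOperator{\key}{key}
\DeclareMathOperator{\rt}{root}

\title{Compact Routing with Stretch $2k-1+\eps$ via Multi-Embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A compact routing scheme delivers messages along short paths while keeping a
small table at each vertex. Under the girth conjecture, tables of size
$\tilde O(n^{1/k})$ cannot give stretch below $2k-1$. Whether this bound can be
attained has been open since the scheme of Thorup and Zwick in 2001, and the
best known guarantee for tables of this size is about $3.05k$.

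We attain the bound up to an arbitrarily small additive term. For every fixed
$k\ge4$ and $\eps>0$, every weighted undirected graph has a labeled routing
scheme with stretch $2k-1+\eps$, tables of $O(n^{1/k}\log^2 n)$ words at every
vertex, and labels and headers of $O(\log n)$ words. There is no handshake.

The main tool is a multi-embedding, in the sense of Bartal and Mendel, into
shallow forests. Giving a vertex several representatives lets us arrange the
landmarks of each destination along a single branch. One visit to a nearby table
can then serve a source that does not know how far away the destination is.
\end{abstract}

\section{Introduction}

The trade-off between the size of routing tables and the length of the routes
has been studied since the work of Peleg and Upfal~\cite{PU89}. Throughout,
$G=(V,E)$ is a connected undirected graph on $n$ vertices with positive edge
weights, and $d$ is its shortest-path metric.

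\begin{definition}[Routing Scheme]
A \emph{labeled routing scheme} gives each vertex a table and a label. A message
starts at a source $u$ and carries the label of its destination $v$ and a
rewritable header. Each vertex it visits chooses an outgoing port using only
these and its own table. Port numbers are fixed in advance by an adversary. The
scheme has \emph{stretch} $\alpha$ if, for all $u,v$, the message reaches $v$
after traveling at most $\alpha\, d(u,v)$.
\end{definition}

We measure space in words. A word holds $O(\log n)$ bits or one distance. The
girth conjecture of Erd\H{o}s for the parameter $k$ asserts that there are
graphs with $\Omega(n^{1+1/k})$ edges and girth at least $2k+2$. It is known for
$k=1,2,3,5$, and it limits what routing can achieve.

\begin{theorem}[\cite{Zin22}]\label{thm:lower}
If the girth conjecture holds for $k$, then stretch less than $2k+1$ requires
$\Omega(n^{1/k}\log n)$ bits at some vertex of some $n$-vertex graph.
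\end{theorem}

Thus $2k-1$ is the least stretch one can hope for with tables of size
$\tilde O(n^{1/k})$. Distance oracles attain it~\cite{TZ05}, and so does routing
after a handshake between the endpoints~\cite{TZ01}. Without a handshake, Thorup
and Zwick~\cite{TZ01} obtained $4k-5$, which is optimal for $k=2$.
Chechik~\cite{Che13} obtained about $3.68k$. Roditty and Tov~\cite{RT15} obtained
$4k-7+\eps$, which is nearly optimal for $k=3$, and posed stretch $2k-1$ for
general $k$ as a challenge. Kadria and Roditty~\cite{KR25} reached about $2.64k$
when only the average table is small, and $2k-1$ for round trips. For worst-case
table size, Chechik, Kadria, Lifshitz and Roditty~\cite{CKLR26} recently obtained
about $3.05k$, as well as a randomized scheme for unweighted graphs whose
expected stretch has leading coefficient $8/3$. We prove:

\begin{theorem}\label{thm:main}
Fix an integer $k\ge4$ and $0<\eps\le1$. Every weighted undirected graph on $n$
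vertices has a labeled routing scheme with stretch $2k-1+\eps$, in which every
table has $O(n^{1/k}\log^2n)$ words and every label and header has $O(\log n)$
words.
\end{theorem}

The guarantee holds for every pair, and forwarding is deterministic. Hidden
constants depend on $k$ and $\eps$, but not on the weights. For $k=4$ the stretch
drops from $9+\eps$ to $7+\eps$. For $k=4$ and $k=6$ the stretch is
unconditionally optimal up to $\eps$. Under the girth conjecture, the two
theorems determine the optimal table size, up to logarithmic factors, for every
stretch $\alpha>7$ that is not an odd integer: it is
$n^{1/\lfloor(\alpha+1)/2\rfloor}$.

To describe the difficulty, put $L=\lceil n^{1/k}\rceil$ and $r=d(u,v)$. A table
holds about $L$ entries. A source can reach about $L^2$ entries by spreading them
over nearby vertices according to $L$ colors and visiting the vertex of the right
color~\cite{AGMNT08,RT15}. Such a visit may add $2r$ to the route. If the message
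then passes through one of $L^2$ global landmarks at distance $(k-2)r$ from $v$,
it travels $(2k-1)r$, so no second visit can be afforded. But the source does not
know $r$. If $r$ is slightly smaller, it needs a landmark closer to $v$, which in
general has a different color. We would like the close landmark to determine the
distant one, so that both can be stored in the same place.

We achieve this with the idea of Bartal and Mendel~\cite{BM04}. They let a point
have several \emph{representatives} in the target space, and ask only that each
path be followed well by some choice of representatives. Their construction tests
the growth of a ball and duplicates a shell where an ordinary embedding would cut
it. They applied it to group Steiner trees and metrical task systems. We need the
following form of their notion.

\begin{definition}[Layered Multi-Embedding]
A \emph{layered multi-embedding} of $C\subseteq V$ of height $h$ is a rooted
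forest $F$, all of whose leaves have depth $h$, together with a map $\f$ from the
nodes of $F$ to $V$ that sends the leaves bijectively onto $C$. The nodes in
$\f^{-1}(x)$ are the representatives of $x$. An edge $zz'$ has length
$d(\f(z),\f(z'))$. \emph{Layer} $l$ consists of the nodes $l$ edges above the
leaves, and the \emph{keys} are the nodes of layer $\min\{h,k-4\}$. For $v\in C$
we write $\key(v)$ and $\rt(v)$ for the key and the root on the branch of its
leaf.
\end{definition}

Keys will be the close landmarks and roots the distant ones. Since a vertex may
have many representatives, we can move it to a better branch without disturbing
the branches that pass through it. In Section~\ref{sec:forests} we do this
repeatedly and obtain the next theorem.

\begin{theorem}\label{thm:embed}
Fix $k\ge4$ and $J\ge1$. Let $W\subseteq V$ be partitioned into \emph{groups},
and let each group $\Gamma$ have radii $s_0(\Gamma),\dots,s_J(\Gamma)>0$. There
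are a partition $W=S_0\cup\dots\cup S_J$, layered multi-embeddings $F_j$ of
$S_j\cup\dots\cup S_J$ of height $\min\{2j,k-2\}$ and polynomial size, and, for
each $j<J$ and $w\in S_j$, a list $\Lambda(w)$ of $O(L^2\log n)$ keys of $F_j$,
with these properties.
\begin{enumerate}
\item The leaves of each tree of $F_j$ belong to one group $\Gamma$. Its edges
between layers $l-1$ and $l$ have length at most $s_{j-\lceil l/2\rceil}(\Gamma)$.
\item If $F_j$ has height $k-2$, then it has $O(L^2\log n)$ roots.
\item For $j<J$, a vertex $u$ and a group $\Gamma$, let
\[B_j(u,\Gamma)=\{v\in S_j\cap\Gamma:\ d(u,v)\le s_j(\Gamma)\}.\]
For every $v\in B_j(u,\Gamma)$, fewer than $L$ vertices $w\in B_j(u,\Gamma)$ have
$\key(v)\notin\Lambda(w)$.
\end{enumerate}
Here and below, the key and the root of $v\in S_j$ are taken in $F_j$.
\end{theorem}

Section~\ref{sec:appl} derives Theorem~\ref{thm:main} from
Theorem~\ref{thm:embed} and from a way of describing nearly shortest paths
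concisely, which is proved in Section~\ref{sec:trees}.

Several ingredients come from earlier work. Overlapping clusters go back to
Awerbuch and Peleg~\cite{AP90}, and Filtser and Le~\cite{FL21} used embeddings
with copies to route with stretch $O(k\log\log n)$. Our landmark hierarchy is that
of Thorup and Zwick~\cite{TZ01,TZ05}. Looking up a global landmark at a colored
neighbor, and carrying waypoints in the header, are the basis of the $5+\eps$
scheme of~\cite{RT15}. Failed lookups are used to raise a lower bound on $r$
in~\cite{KR25}, and Chechik's scheme~\cite{Che13} also makes trial detours. The
path descriptions in Section~\ref{sec:trees} follow the analysis of emulators and
hopsets in~\cite{TZ06,HP19}.

\section{Application to Routing}\label{sec:appl}

Let $\delta=\eps/(16k^2)$ and $\eta=1+\delta$. We may assume that $n$ is large in
terms of $k$ and $\eps$. For sets $A_i\subseteq V$ we write $h_i(x)=d(x,A_i)$,
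where the distance to the empty set is infinite.

\begin{proposition}\label{prop:routes}
There are sets $V=A_0\supseteq A_1\supseteq\dots\supseteq A_k=\emptyset$, with
$A_{k-2}\ne\emptyset$, such that:
\begin{enumerate}
\item For all $x\in V$, $a\in\{1,2\}$ and $0\le i\le k-a$, we have
$|\{c\in A_i: d(x,c)<h_{i+a}(x)\}|=O(L^a\log n)$.
\item For every $u$, at most $4L$ vertices $v$ satisfy $d(u,v)<h_1(v)$.
\item One can store $O(L\log^2n)$ words at each vertex so that, for all $x,y$,
some header of $O(\log n)$ words takes a message from $x$ to $y$ along a walk of
length at most $\eta\,d(x,y)$.
\end{enumerate}
\end{proposition}

We call the header in item 3 a \emph{route}. A route to a forest node $z$ is a
route to $\f(z)$, and $d(v,z)$ means $d(v,\f(z))$. All movement will be along
routes. We define the \emph{cost} of a journey as the sum of the distances between
the endpoints of its routes, so the length traveled is at most $\eta$ times the
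cost.

\paragraph{Landmarks.}
Write $k-2=b+2m$ with $b\in\{0,1\}$, and let $H_t=h_{b+2t}$ for $0\le t\le m+1$.
Note that $H_{m+1}=\infty$. For each \emph{level} $t\le m$, let $c_t(v)$ be a
vertex of $A_{b+2t}$ nearest to $v$. Let $R_t(v)$ be $H_t(v)$ rounded down to an
integer power of $\eta$, with $0$ left unchanged. The set
\[D_t(w)=\{c\in A_{b+2t}:\ d(w,c)<H_{t+1}(w)\}\]
has size $O(L^2\log n)$. For $t<m$ let $U_t(\theta)=\{x:R_{t+1}(x)=\theta\}$.

Let $\ell=\lceil KL\log n\rceil$ for a large constant $K$. For $U\subseteq V$, let
$N(u,U)$ consist of the $\ell$ members of $U$ nearest to $u$, or all of $U$ if
$|U|<\ell$. Its \emph{radius} is the largest distance from $u$ to one of its
members.

\paragraph{Forests.}
Apply Theorem~\ref{thm:embed} to $W=\{v:R_m(v)>0\}$, grouped by the value of
$R_m$. Put $j^*=\lceil(k-2)/2\rceil$. The group with value $R$ gets the radii
\[s_j=s\,\eta^{-\max\{0,\,j-j^*\}},\qquad\text{where}\quad
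s=\frac{k-1}{(k-2)^2}\,R .\]
Let $J$ be the least index with $\eta^{J-j^*}\ge\bigl(\frac{k-1}{k-2}\bigr)^2$.
Then $J=O(1)$ and $s_J\le R/(k-1)$. We call $F_j$ \emph{complete} if $j\ge j^*$,
that is, if its height is $k-2$. For $v\in S_j$ with $R_m(v)=R$, property 1 gives
\begin{align}
s+d(v,\key(v))&\le(k-3)s\le R, \label{eq:key}\\
d(v,\rt(v))&\le(k-2)\eta^k s_j\qquad\text{if } j\ge j^*. \label{eq:root}
\end{align}
For $w\in S_j$ with $j^*\le j<J$, the \emph{weight} of a root of $F_j$ is the
number of keys of $\Lambda(w)$ below it. The root is \emph{heavy for $w$} if its
weight exceeds $L$, and \emph{light for $w$} otherwise. Only $O(L\log n)$ roots
are heavy for $w$.

\paragraph{Colors.}
Give every vertex and every forest node $z$ an independent uniform color
$\chi(z)\in\{1,\dots,L\}$. By the Chernoff bound, for any $n^3$ sets specified in
advance there is a coloring such that, for each of these sets $X$,
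\begin{equation}\label{eq:color}
\begin{gathered}
\text{every color occurs at most $2|X|/L+O(\log n)$ times in $X$,}\\
\text{and at least $|X|/(2L)$ times if $|X|\ge\ell$.}
\end{gathered}
\end{equation}
We fix such a coloring for all the sets to which \eqref{eq:color} is applied
below. There are fewer than $n^3$ of them, and none depends on the colors.

\begin{lemma}\label{lem:hosts}
Let $B=B_j(u,\Gamma)$ have at least $\ell$ members, and let
$g:B\to\{1,\dots,L\}$ be any map. One can choose a vertex $w_\gamma\in B$ of each
color $\gamma$ so that $\key(v)\in\Lambda(w_{g(v)})$ for all but $O(L\log n)$
vertices $v\in B$.
\end{lemma}
\begin{proof}
The set $M(v)=\{w\in B:\key(v)\notin\Lambda(w)\}$ has fewer than $L$ members. By
\eqref{eq:color} it has $O(\log n)$ members of each color, whereas $B$ has at
least $|B|/(2L)$. Choose each $w_\gamma$ uniformly among the members of $B$ of
color $\gamma$. Then $w_{g(v)}\in M(v)$ with probability $O(L\log n/|B|)$. Summing
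over $v$ bounds the expected number of exceptions by $O(L\log n)$.
\end{proof}

Taking $g(v)=\chi(\key(v))$ defines the \emph{key hosts} of $u$ for $(j,\Gamma)$.
When $F_j$ is complete, taking $g(v)=\chi(\rt(v))$ defines its \emph{root hosts}.

\paragraph{Tables and labels.}
Every vertex stores the data of Proposition~\ref{prop:routes}(3). In its role as a
source, $u$ also stores:
\begin{itemize}
\item[(T1)] A route to each $v$ with $d(u,v)<h_1(v)$.
\item[(T2)] The set $N(u,V)$, and the sets $N(u,U_t(\theta))$ for $t<m$ and all
powers $\theta$ of $\eta$ in the interval $[H_{t+1}(u)/4,\,2H_{t+1}(u)]$. Each
set comes with its radius, the colors of its members, and routes to and from them.
\item[(T3)] The following for each nonempty $B=B_j(u,\Gamma)$ with $j<J$. If
$|B|<\ell$, routes to all members of $B$. Otherwise, routes to and from its hosts,
and routes to the exceptions in Lemma~\ref{lem:hosts} for each kind of host. In
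addition, for each root host $w$, the roots of color $\chi(w)$ that are heavy for
$w$, with routes from $u$ to them.
\end{itemize}
To answer requests from others, each vertex $w$ stores:
\begin{itemize}
\item[(T4)] A route to each $z$ with $\chi(z)=\chi(w)$ that lies in some $D_t(w)$,
or lies in $\Lambda(w)$, or is a root of a complete forest.
\item[(T5)] If $w\in S_j$ and $j^*\le j<J$, a route to each key in $\Lambda(w)$
whose root is light for $w$ and has color $\chi(w)$.
\end{itemize}
The label of $v$ contains its name and, for each $t\le m$, the number $R_t(v)$ and
the name and color of $c_t(v)$. If $v\in S_j$, it also contains $j$ and the names
and colors of $\key(v)$ and $\rt(v)$. For each of these landmarks it contains a
route from the landmark to $v$. A label therefore has $O(\log n)$ words.

\begin{lemma}\label{lem:size}
Every table has $O(L\log^2n)$ words.
\end{lemma}
\begin{proof}
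It suffices to show that (T1)--(T5) contain $O(L\log n)$ routes. For (T1) this is
Proposition~\ref{prop:routes}(2). Item (T2) has $O(1)$ sets of size at most
$\ell$. For (T4), apply \eqref{eq:color} to $O(1)$ sets of size $O(L^2\log n)$.

Consider (T3). If $B_j(u,\Gamma)$ is nonempty and $\Gamma$ has value $R$, then
some $v\in\Gamma$ has $d(u,v)\le s\le 3R/4$. Hence $R/4\le H_m(u)\le3R$, which
leaves $O(1)$ groups. For each $(j,\Gamma)$ there are at most $2L$ hosts and
$O(L\log n)$ exceptions. By \eqref{eq:color}, each root host contributes
$O(\log n)$ heavy roots.

For (T5), let $Y_i$ be the set of roots that are light for $w$ and have weight in
$[2^i,2^{i+1})$. By \eqref{eq:color}, the number of stored keys is at most
\[\sum_{i:\,2^i\le L}2^{i+1}\Bigl(\frac{2|Y_i|}{L}+O(\log n)\Bigr)
\le\frac{4|\Lambda(w)|}{L}+O(L\log n)=O(L\log n).\qedhere\]
\end{proof}

\paragraph{Routing.}
Fix a source $u$ and a destination $v\ne u$. Write $r=d(u,v)$ and $R_t=R_t(v)$. If
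$u$ stores a route to $v$, it uses that route. Assume from now on that it does
not.

The source first computes $\rho$, the largest of the following numbers:
\begin{itemize}
\item the radius of $N(u,V)$;
\item for each $t<m$, the radius of $N(u,U_t(R_{t+1}))$ if this set is stored in
(T2), and $R_{t+1}/2$ otherwise;
\item the number $R_0$, which is $0$ when $b=0$.
\end{itemize}

\begin{lemma}\label{lem:rho}
We have $0<\rho\le r$ and $R_0\le b\rho$. Each stored set used in the definition
of $\rho$ contains every color.
\end{lemma}
\begin{proof}
Each such set has the form $N(u,U)$ with $v\in U\setminus N(u,U)$. It therefore
has $\ell$ members, contains every color, and has radius in $(0,r]$. Suppose that
the set for $\theta=R_{t+1}>0$ is not stored. If $\theta>2H_{t+1}(u)$, then
$r\ge H_{t+1}(v)-H_{t+1}(u)>\theta/2$. If $\theta<H_{t+1}(u)/4$, then
$r\ge H_{t+1}(u)-\eta\theta>\theta/2$. Finally, if $b=1$, then
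$R_0\le h_1(v)\le r$ by (T1).
\end{proof}

Let $z$ be a landmark in the label of $v$. To \emph{probe $w$ for $z$}, the
message goes from $u$ to $w$, carrying the return route. If $w$ stores a route to
$z$, the probe \emph{succeeds}, and the message continues to $z$ and then to $v$.
Otherwise it returns to $u$. A failed probe costs $2d(u,w)$. By the triangle
inequality, a successful one costs at most
\begin{equation}\label{eq:probe}
r+2d(u,w)+2d(v,z).
\end{equation}

To \emph{probe level $t$} means to probe a vertex $w$ of color $\chi(c_t(v))$ for
$c_t(v)$. We take $w$ from $N(u,U_t(R_{t+1}))$ if $t<m$, and from $N(u,V)$ if
$t=m$. By the definition of $\rho$, this is possible if $t=m$ or $R_{t+1}>2\rho$,
and then $d(u,w)\le\rho$. A probe of level $m$ always succeeds, because
$D_m(w)=A_{k-2}$. If a probe of level $t<m$ fails, then $c_t(v)\notin D_t(w)$, so
\begin{equation}\label{eq:fail}
R_{t+1}\le H_{t+1}(w)\le d(w,c_t(v))\le\rho+r+\eta R_t .
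\end{equation}

The source now compares $R_m$ with $\rho$. If $R_m\le(k-2)\rho$, it probes level
$m$, at a cost of at most $r+2\rho+2\eta R_m\le\eta(2k-1)r$. The next two
propositions treat the other cases. The first is where the forests are needed.

\begin{proposition}\label{prop:near}
If $(k-2)\rho<R_m\le(k-1)\rho$, the message can be delivered at a cost of at most
$\eta^k(2k-1)r$.
\end{proposition}
\begin{proof}
Since $R_m>0$, the vertex $v$ lies in some $S_j$ and some group $\Gamma$, and the
source reads both from the label. If $u$ has no hosts for $(j,\Gamma)$, it skips
step 1 below. This is always so when $j=J$.

\emph{Step 1: try the key.} Suppose that $F_j$ is complete, and that $\rt(v)$ is
light for the root host of color $\chi(\rt(v))$. The source can test this using
(T3). It then probes that root host for $\key(v)$. Otherwise it probes the key
host of color $\chi(\key(v))$ for $\key(v)$. Hosts are within distance $s_j\le s$
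of $u$. If the probe succeeds, then by \eqref{eq:probe} and \eqref{eq:key} the cost
is at most
\[r+2R_m\le r+2(k-1)\rho\le(2k-1)r .\]

We claim that if step 1 is skipped or fails, then $r\ge s_j$. For $j=J$ we have
$r\ge\rho\ge R_m/(k-1)\ge s_J$. Let $j<J$ and suppose that $r<s_j$. Then
$v\in B_j(u,\Gamma)$. Since $u$ stores no route to $v$, (T3) shows that the hosts
exist and that $v$ is not an exception. So $\key(v)$ is on the list of the host
that is probed. That host stores a route to it, by (T5) for a root host and by
(T4) for a key host. The probe succeeds, which proves the claim.

\emph{Step 2, if $F_j$ is complete: use the root.} There are three possibilities.
\begin{itemize}
\item Step 1 was skipped. The source probes a vertex of $N(u,V)$ of color
$\chi(\rt(v))$ for $\rt(v)$. This succeeds by (T4).
\item Step 1 failed at a root host. The message does not return to $u$. By (T4)
this same host stores a route to $\rt(v)$, and the message follows it.
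\item Step 1 failed at a key host. Then $\rt(v)$ is heavy for the root host of its
color, so $u$ stores a route to $\rt(v)$ by (T3). The message returns to $u$ and
follows that route.
\end{itemize}
From the root it proceeds to $v$. In each case the message has made a single
detour, to a vertex within distance $r$ of $u$. By \eqref{eq:root} and $s_j\le r$,
the total cost is at most
\[3r+2d(v,\rt(v))\le3r+2(k-2)\eta^k r\le\eta^k(2k-1)r .\]

\emph{Step 2, if $F_j$ is not complete: probe level $m$.} Here $s_j=s$, so
$r\ge s$. Also $\rho+R_m<\frac{k-1}{k-2}R_m=(k-2)s$. The total cost, including
step 1, is at most
\[2s+r+2\rho+2\eta R_m\le r+2\eta(k-1)s\le\eta(2k-1)r .\qedhere\]
\end{proof}

\begin{proposition}\label{prop:far}
If $R_m>(k-1)\rho$, the message can be delivered at a cost of at most
$\eta(2k-1)\bar r$, where $\bar r=r/(1-k\delta)$.
\end{proposition}
\begin{proof}
Rescale so that $\rho=1$. Define the \emph{gaps} $g_t=R_{t+1}-R_t$ for $t<m$. The
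source keeps the number $\nu$ of failed probes and a number $e\ge0$, both
initially $0$. We will maintain $1+e\le\bar r$. Call level $t$ \emph{affordable}
if
\[\nu+1+R_t\le(k-1)(1+e).\]
Since $R_t$ is nondecreasing in $t$, the affordable levels form an initial
segment. If level $m$ is affordable, the source probes it. Otherwise it probes an
affordable level $t$ with the largest gap. On failure it increases $\nu$ by one,
replaces $e$ by $g_t-2$, and repeats.

An affordable level has $R_t\le k\bar r$. If its probe fails, \eqref{eq:fail}
gives $g_t\le1+r+k\delta\bar r=1+\bar r$, so the invariant is preserved. If its
probe succeeds, the total cost is at most
\[2\nu+r+2+2\eta R_t\le r+2\eta(k-1)(1+e)\le\eta(2k-1)\bar r .\]
It remains to show that the procedure is well defined and ends.

Let $\sigma=(k-1-m)e-\nu$, which is initially $0$. Consider an iteration with
$\sigma\ge0$ in which level $m$ is not affordable. Level $0$ is affordable,
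because $\nu\le(k-1)e$ and $1+R_0\le2$. Let $T<m$ be the last affordable level,
and let $2+e'$ be the largest of $g_0,\dots,g_T$. Then
\[R_{T+1}\le b+(T+1)(2+e')=k-2-2(m-T-1)+(T+1)e' .\]
Since level $T+1$ is not affordable, it follows that
\[(T+1)e'>me+\sigma+2(m-T-1).\]
The right side is nonnegative, so $e'>0$. As $T+1\le m$, we get
\begin{equation}\label{eq:progress}
m(e'-e)>\sigma+2(m-T-1).
\end{equation}
In particular, the chosen gap exceeds $2+e\ge2$, so the probe is possible. If the
probe fails, then, using $k-1-m\ge m$, the new value of $\sigma$ satisfies
\begin{equation}\label{eq:slack}
\sigma'\ge\sigma+m(e'-e)-1>2\sigma+2(m-T-1)-1 .
\end{equation}

Suppose that the first iteration fails. If it has $T\le m-2$, then $\sigma'>1$,
and by \eqref{eq:slack} the bound $\sigma>1$ persists through all later failures.
By \eqref{eq:progress} the probed gaps strictly increase, so there are at most $m$
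failures.

If instead the first iteration has $T=m-1$, then all gaps are at most $2+e'$.
Hence $k-1<R_m\le k-2+me'$, which gives $me'>1$. With $\nu=1$ we have
\[\nu+1+R_m\le k+me'<k-1+2me'\le(k-1)(1+e').\]
So level $m$ is affordable, and the second probe succeeds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:size} bounds the tables. A header holds at most two routes, the
names of the source and the requested landmark, and $O(1)$ words of state. In
every case the length traveled is at most
\[\frac{\eta^{k+1}}{1-k\delta}\,(2k-1)r\le e^{4k\delta}(2k-1)r
\le(1+8k\delta)(2k-1)r\le(2k-1+\eps)r .\qedhere\]
\end{proof}

\section{Multi-Embedding into Layered Forests}\label{sec:forests}

Each round of the construction applies a growth test. A vertex that sees many keys
nearby gets a new representative under a sparse sample of those keys. A vertex
that sees few keys stops, and its list then contains most of the keys that its
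neighbors need.

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Let $Q=\lceil3L^2\ln n\rceil$. We construct sets
$W=C_0\supseteq C_1\supseteq\dots\supseteq C_J$ and a layered multi-embedding
$F_j$ of each $C_j$. We then put $S_j=C_j\setminus C_{j+1}$ for $j<J$, and
$S_J=C_J$. The forest $F_0$ has one isolated node for each vertex of $W$. Suppose
that $F_j$ has been built, with $j<J$. Within this round, all keys are taken in
$F_j$.

\emph{The growth test.} For $x\in V$ and a group $\Gamma$, let
\[P(x,\Gamma)=\{v\in C_j\cap\Gamma:\ d(x,v)\le s_j(\Gamma)\}.\]
Give each $w\in C_j$ an empty list, and call $w$ \emph{full} once its list has $Q$
keys. Repeat the following for as long as possible. Choose $x$, $\Gamma$, a vertex
$y\in P(x,\Gamma)$, and a set $X$ of exactly $L$ vertices of $P(x,\Gamma)$ that
are not full and whose lists do not contain $\key(y)$. Add $\key(y)$ to these $L$
lists, and record the \emph{bundle} $(x,y,X)$, whose key is $\key(y)$.

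Each bundle fills $L$ of the at most $nQ$ places in the lists, so there are at
most $nQ/L$ bundles. Let $C_{j+1}$ be the set of full vertices at the end. For
$w\in S_j$, let $\Lambda(w)$ be its final list.

This already gives property 3. Indeed, if $v\in B_j(u,\Gamma)$ and $L$ members of
$B_j(u,\Gamma)$ lacked $\key(v)$, they would form another bundle with $x=u$ and
$y=v$.

\emph{The new representatives.} Sample each key of $F_j$ independently with
probability $L^{-2}$. Start $F_{j+1}$ with the subtrees of $F_j$ rooted at the
sampled keys. For each bundle $(x,y,X)$ whose key is sampled, attach a new
representative of $x$ as a child of the old leaf of $y$. For each $w\in C_{j+1}$,
choose one such bundle with $w\in X$, and attach a new representative of $w$ as a
child of that bundle's representative of $x$. These last nodes are the new leaves.
Delete every node that has no new leaf in its subtree.

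A full vertex belongs to $Q$ bundles with distinct keys. The probability that none
of these keys is sampled is at most $(1-L^{-2})^Q\le n^{-3}$. If this happens, we
discard the vertex and declare the construction a failure. The probability of
failure over all rounds is at most $Jn^{-2}$.

If $F_j$ has height $h$, then $F_{j+1}$ has height $\min\{h,k-4\}+2$. By
induction, $F_j$ has height $\min\{2j,k-2\}$. Each round adds at most $n+nQ/L$
nodes, so the forests have polynomial size.

\emph{Edge lengths.} A bundle involves vertices $y$ and $w\in X$ of a single group
$\Gamma$, and both are within $s_j(\Gamma)$ of $x$. So the two new layers of edges
have length at most $s_j(\Gamma)$, and the leaves of a tree stay in one group.
Every retained edge moves up two layers as $j$ increases by one. Property 1
follows by induction.

\emph{Layer sizes.} Let $Z_{j,l}$ be the number of nodes in layer $l$ of $F_j$. A
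node of layer 1 of $F_{j+1}$ comes from a bundle whose key was sampled. A node of
layer $l+2$ comes from a node of layer $l$ of $F_j$, and that node lies at or
below exactly one key, which was sampled. Therefore
\[Z_{j+1,0}\le n,\qquad \E Z_{j+1,1}\le\frac{nQ}{L^3},\qquad
\E Z_{j+1,l+2}\le\frac{\E Z_{j,l}}{L^2}.\]
By induction, $\E Z_{j,l}\le(Q/L^2)\,n/L^l$ for all $j$ and $l$. Since $n\le L^k$,
this gives $\E Z_{j,k-2}\le Q$. By Markov's inequality, with probability at least
$1/2$ the forests of height $k-2$ have at most $2(J+1)Q$ roots in total. For large
$n$, this event and the success of the construction occur together with positive
probability, which gives property 2. For bounded $n$ the theorem is trivial: take
$S_0=W$ and let each list contain all keys.
\end{proof}

Once the height reaches $k-2$, each round cuts off the two top layers of edges and
adds two at the bottom. With the decreasing radii of Section~\ref{sec:appl}, this
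replaces long edges by shorter ones without raising the bound on the number of
roots. A vertex stops at a radius where its key serves the sources inside that
radius and its root serves those outside it.

\section{Multi-Embedding into Shortest-Path Trees}\label{sec:trees}

It remains to prove Proposition~\ref{prop:routes}. We use two published results.

\begin{lemma}[\cite{TZ01}]\label{lem:centers}
For every $1\le L\le n$ there is a set $A^*\subseteq V$ of size $O((n/L)\log n)$
such that, for each $u$, at most $4L$ vertices $v$ satisfy $d(u,v)<d(v,A^*)$.
\end{lemma}

\begin{lemma}[\cite{FG01,TZ01}]\label{lem:tree}
In a tree with at most $n$ vertices and fixed port numbers of $O(\log n)$ bits,
one can assign labels of $O(\log^2n)$ bits so that the labels of $x$ and $y$
determine the first port on the tree path from $x$ to $y$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:routes}]
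Let $A_1$ be the union of $A^*$ and a random set that contains each vertex
independently with probability $1/L$. For $1\le i\le k-2$, obtain $A_{i+1}$ by
keeping each member of $A_i$ independently with probability $1/L$. Item 2 holds
because $A^*\subseteq A_1$.

Let $i+a<k$. Given $A_i$, its members belong to $A_{i+a}$ independently, each with
probability at least $L^{-a}$. So with high probability, for every $x$, the set
$A_{i+a}$ contains one of the $O(L^a\log n)$ members of $A_i$ nearest to $x$,
unless $A_i$ is smaller than that. For $i+a=k$, the Chernoff bound gives
$|A_i|=O(L^a\log n)$. It also gives $A_{k-2}\ne\emptyset$. Fix an outcome with all
these properties. This proves item 1.

Let the \emph{rank} of $c$ be the largest $i$ with $c\in A_i$. If $c$ has rank
$i$, its \emph{cluster} is $C(c)=\{x:d(x,c)<h_{i+1}(x)\}$. We use three standard
facts.
\begin{itemize}
\item[(a)] If $c\in A_i$ and $d(x,c)<h_{i+1}(x)$, then $x\in C(c)$. This holds
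because $h_i(x)$ is nondecreasing in $i$.
\item[(b)] If $c$ has the highest rank among the vertices of $A_i$ nearest to $x$,
then $x\in C(c)$. Otherwise a vertex of higher rank would be at least as near.
\item[(c)] If $x\in C(c)$, then $C(c)$ contains every shortest path from $x$ to
$c$. This holds because each $h_i$ is $1$-Lipschitz or identically infinite.
\end{itemize}
By (c), each cluster is spanned by a shortest-path tree rooted at its center.
These trees form a multi-embedding in which, by item 1, each vertex has
$O(L\log n)$ representatives. A vertex stores its label from
Lemma~\ref{lem:tree} in each tree that contains it. This takes $O(L\log^2n)$ words.

A \emph{link} is either an edge of $G$, or the tree path between a center and a
member of its cluster, in either direction. A link is described by a port number,
or by the name of a tree and the tree label of the target. So a walk made of
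$O(1)$ links can be followed using a header of $O(\log n)$ words.

Let $q=\lceil4k/\delta\rceil$. We prove the following by induction on
$i=0,\dots,k-1$.
\begin{quote}
If $D>0$, $d(x,y)\le D$ and $\max\{h_{i+1}(x),h_{i+1}(y)\}>2D$, then $x$ and $y$
are joined by a walk of at most $(2q)^i$ links and of length at most
$d(x,y)+4iD/q$.
\end{quote}
By symmetry, assume that $h_{i+1}(y)>2D$. For $i=0$, fact (a) gives $y\in C(x)$,
and one link suffices.

For $i\ge1$, cut a shortest path from $x$ to $y$ into at most $q$ subpaths of
length at most $D/q$, with consecutive subpaths joined by single edges. Call a
subpath \emph{good} if its first vertex $z$ has $h_i(z)>2D/q$. By induction, a
good subpath can be replaced by at most $(2q)^{i-1}$ links, adding at most
$4(i-1)D/q^2$ to its length. Follow these replacements and the joining edges until
reaching either $y$ or the first vertex $z$ of a subpath that is not good.

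In the second case, (b) gives $c\in A_i$ with $z\in C(c)$ and $d(z,c)\le2D/q$.
Then $d(y,c)\le D+2D/q<h_{i+1}(y)$, so $y\in C(c)$ by (a). We finish with the
links from $z$ to $c$ and from $c$ to $y$, which add at most $4D/q$. In both cases
the walk has at most $q((2q)^{i-1}+1)\le(2q)^i$ links, and its length exceeds
$d(x,y)$ by at most $4iD/q$.

Finally, for $x\ne y$ take $i=k-1$ and $D=d(x,y)$. Since $h_k=\infty$, we obtain a
walk of $O(1)$ links and of length at most $(1+\delta)d(x,y)$. This proves item 3.
\end{proof}

\section{Discussion}

Theorem~\ref{thm:main} leaves the additive $\eps$. It comes from rounding the
radii and from the approximate routes of Section~\ref{sec:trees}. We do not know
whether stretch exactly $2k-1$ is possible, even for $k=3$.

The hidden constants are $(k/\eps)^{O(k)}$, mostly because of the number of links
in a route. Our scheme therefore does not supersede the earlier ones when $k$ is
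close to $\log n$. It would be interesting to make this dependence polynomial in
$k$. The scheme also rewrites headers and lets a message return to its source, and
it is natural to ask what stretch is possible when either is forbidden.

\begin{thebibliography}{99}\small
\bibitem{AGMNT08} I.~Abraham, C.~Gavoille, D.~Malkhi, N.~Nisan and M.~Thorup.
Compact name-independent routing with minimum stretch. \emph{ACM Trans.
Algorithms} 4(3), 2008.
\bibitem{AP90} B.~Awerbuch and D.~Peleg. Sparse partitions. In \emph{FOCS}, 1990.
\bibitem{BM04} Y.~Bartal and M.~Mendel. Multi-embedding of metric spaces.
\emph{SIAM J. Comput.} 34(1), 2004.
\bibitem{Che13} S.~Chechik. Compact routing schemes with improved stretch. In
\emph{PODC}, 2013.
\bibitem{CKLR26} S.~Chechik, A.~Kadria, G.~Lifshitz and L.~Roditty. Optimal
(randomized) compact routing schemes. arXiv:2611.04744, 2026.
\bibitem{FL21} A.~Filtser and H.~Le. Clan embeddings into trees, and low treewidth
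graphs. In \emph{STOC}, 2021.
\bibitem{FG01} P.~Fraigniaud and C.~Gavoille. Routing in trees. In \emph{ICALP},
2001.
\bibitem{HP19} S.-E.~Huang and S.~Pettie. Thorup--Zwick emulators are universally
optimal hopsets. \emph{Inform. Process. Lett.} 142, 2019.
\bibitem{KR25} A.~Kadria and L.~Roditty. Compact routing schemes in undirected and
directed graphs. arXiv:2503.13753, 2025.
\bibitem{PU89} D.~Peleg and E.~Upfal. A trade-off between space and efficiency for
routing tables. \emph{J. ACM} 36(3), 1989.
\bibitem{RT15} L.~Roditty and R.~Tov. New routing techniques and their
applications. In \emph{PODC}, 2015. arXiv:1407.6730.
\bibitem{TZ01} M.~Thorup and U.~Zwick. Compact routing schemes. In \emph{SPAA},
2001.
\bibitem{TZ05} M.~Thorup and U.~Zwick. Approximate distance oracles. \emph{J. ACM}
52(1), 2005.
\bibitem{TZ06} M.~Thorup and U.~Zwick. Spanners and emulators with sublinear
distance errors. In \emph{SODA}, 2006.
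\bibitem{Zin22} A.~Zinovyev. Space-stretch tradeoff in routing revisited. In
\emph{DISC}, LIPIcs 246, 37:1--37:16, 2022.
\end{thebibliography}

\end{document}
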